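\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\e}{\mathbf{e}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Nonlinear Landau damping for the screened Vlasov--Poisson system outside a non-trapping obstacle in $\R^3$}
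\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove nonlinear Landau damping for a plasma surrounding a specularly reflecting body. The model is the screened Vlasov--Poisson system, or the system with massless electrons, outside an arbitrary smooth non-trapping obstacle in $\R^3$. Small, bounded, localized perturbations of a radially decreasing equilibrium, such as the Maxwellian, give global solutions which scatter to free transport. Up to a factor $t^{\delta}$, the density decays at the free transport rate in $L^p$ for $1\le p\le3$, and for all $p\le\infty$ if the obstacle is convex. Earlier damping results near homogeneous equilibria concern domains without boundary. The proof uses no derivative of the data or of the billiard flow.
\end{abstract}

\section{Introduction}
Let $\cO\subset\R^3$ be a compact set with smooth boundary, let $\Omega=\R^3\setminus\cO$, and let $n$ be the unit normal pointing into $\Omega$. We study the long time behavior of the system
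\begin{equation}\label{VP}
\begin{cases}
\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\\
E=-\nabla\phi,\qquad-\Delta\phi+\phi=\int_{\R^3}F\,dv-1+A(\phi),
\end{cases}
\end{equation}
for $(x,v)\in\Omega\times\R^3$, with the boundary conditions
\begin{equation}\label{BC}
F(t,x,v)=F(t,x,v-2(v\cdot n)n),\qquad\text{and either }\phi=0\text{ or }\partial_n\phi=0,\qquad x\in\partial\Omega .
\end{equation}
Here $F$ is the distribution of the ions and $E$ is the electric field. The obstacle reflects the particles, and it is either grounded or insulating. We take $A=0$ (the screened system) or $A(\phi)=1+\phi-e^\phi$ (massless electrons).

Landau \cite{La} discovered that the field of a collisionless plasma decays near a stable homogeneous equilibrium, and Penrose \cite{Pe} identified the stability condition. On the torus, the nonlinear theory is due to Mouhot and Villani \cite{MV}; see also \cite{BMM1,GNR}. In $\R^3$, Bedrossian, Masmoudi and Mouhot \cite{BMM2} treated the screened system for Sobolev data. Han-Kwan, Nguyen and Rousset \cite{HNR} combined the Lagrangian method of Bardos and Degond \cite{BD} with dispersive bounds for the linearized resolvent, and obtained $\|\rho(t)\|_{L^\infty}\lesssim t^{-3}\log t$. Huang, Nguyen and Xu \cite{HNX} removed the logarithm for $C^{1,a}$ data and included massless electrons. For two dimensions, two species and large boxes, see \cite{HNX2,WXX,HL}. For the unscreened system, see \cite{IPWW,IN,Max}.

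None of these works allows a boundary. With specular reflection, global well-posedness is known in convex containers \cite{HV,CI}, and Lagrangian weak solutions exist in general domains \cite{FR}. Reflection can create singularities from smooth data \cite{Guo}. Decay has been proved when particles are lost at the wall, near vacuum \cite{HPS} or under gravity \cite{Kim}. To our knowledge, no nonlinear damping theorem near a homogeneous equilibrium was known in the presence of a reflecting obstacle, even for a ball.

We write $F=\mu(v)+f$. The system is autonomous, and it is convenient to start at $t=1$. Then
\begin{equation}\label{pert}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=-E\cdot\nabla_v\mu,\qquad f|_{t=1}=f_0,\\
E=-\nabla\phi,\qquad-\Delta\phi+\phi=\rho+A(\phi),\qquad\rho=\int_{\R^3}f\,dv ,
\end{cases}
\end{equation}
with the boundary conditions \eqref{BC}. We make two assumptions.

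\begin{assumption}\label{A1}
$\mu(v)=\mu_0(|v|^2/2)$ and $\int\mu\,dv=1$. The function $\mu_0\in C^\infty([0,\infty))$ decays rapidly together with all its derivatives, and $\mu_0'<0$.
\end{assumption}

A \emph{generalized ray} is a Lipschitz curve $X:\R\to\overline\Omega$ with $|\dot X|=1$ a.e.\ and $\ddot X=n(X)\,\mathfrak m$, where $\mathfrak m\ge0$ is a Radon measure carried by $\{s:X(s)\in\partial\Omega\}$. Such a curve may reflect on the boundary or glide along it.

\begin{assumption}\label{A2}
The obstacle is non-trapping: no generalized ray is bounded.
\end{assumption}

This is the non-trapping condition of scattering theory \cite{MS}, written with Newton's law. It holds for every star-shaped obstacle, by Morawetz's observation \cite{Mo} that $x\cdot n\ge0$ gives $(|X|^2)''\ge2$. We make no assumption on the curvature or on the order of tangency of rays.

Solutions are understood in the Lagrangian sense, defined in Section \ref{S2}. Our main theorem is the following.

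\begin{theorem}\label{main}
Let Assumptions \ref{A1} and \ref{A2} hold and let $\delta>0$. There are $\epsilon_0,C>0$ with the following property. If $f_0$ is measurable and
\begin{equation}\label{data}
|f_0(x,v)|\le\epsilon\,(1+|x|+|v|)^{-15},\qquad 0<\epsilon\le\epsilon_0,
\end{equation}
then \eqref{pert} has a global solution, and every solution satisfies
\begin{equation}\label{decay}
|\rho(t,x)|+|\phi(t,x)|+|E(t,x)|\le C\epsilon\,t^{\delta}\Big(\frac{t}{(t+|x|)^4}+\frac1{(1+|x|)^2(t+|x|)^2}\Big).
\end{equation}
In particular $\|(\rho,E)(t)\|_{L^\infty}\lesssim\epsilon t^{-2+\delta}$ and
\begin{equation}\label{Lp}
\|(\rho,E)(t)\|_{L^p(\Omega)}\lesssim\epsilon\,t^{-3(1-1/p)+\delta},\qquad1\le p\le3 .
\end{equation}
If $\cO$ is convex, the last term of \eqref{decay} can be dropped, and \eqref{Lp} holds for all $1\le p\le\infty$.
\end{theorem}

\begin{remark}
The rate of $\rho$ in \eqref{Lp} is optimal up to the arbitrarily small loss. Indeed, \eqref{rep} below and the invariance of Lebesgue measure give $\int\rho(t)\,dx=\iint f_0$. By \eqref{decay}, the mass of $|\rho|$ outside $\{|x|\le t^{1+2\delta}\}$ tends to $0$. So if $\iint f_0\neq0$, then $\|\rho(t)\|_{L^p}\gtrsim t^{-3(1-1/p)-6\delta}$ for large $t$.
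\end{remark}

\begin{remark}
We do not prove uniqueness; the estimates hold for all solutions. For non-convex obstacles we do not know whether the last term of \eqref{decay}, which matters only for $|x|\lesssim\sqrt t$, is necessary.
\end{remark}

\begin{corollary}\label{scat}
Extend $f$ by $0$ to $x\in\cO$. For each solution in Theorem \ref{main} there is $f_\infty\in L^2(\R^6)$ such that $f(t,z+tv,v)\to f_\infty(z,v)$ in $L^2(\R^6)$ as $t\to\infty$.
\end{corollary}

We now describe the proof. As in \cite{HNR,HNX}, we write the density as $S+G*S$, where $G$ is the linearized resolvent and $S$ collects the data and a reaction term. In $\R^3$, the kernel of $G$ is $O((t+|x|)^{-4})$ for $t\ge 1$ \cite[Theorem 3.6]{HNX}. That proof uses the spatial Fourier transform, which is not available here, and a curved wall can focus rays. We show that the same bound holds when it is tested on radial majorants. The spectral theorem for the billiard flow gives a Penrose-type coercivity, and a conjugation in the manner of Combes and Thomas \cite{CT} localizes it in space.

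In the nonlinear problem we have no modulus of continuity for the billiard flow, so we compare the true and the linearized characteristics quantitatively only when they avoid the obstacle. The other particles are few. A virial argument shows that they escape, and we bound their contribution by its size. Near the obstacle, the missing small constant comes from almost everywhere continuity of the flow. One difficulty remains. The scattered particles are only bounded, so $E$ decays no faster than $\rho$, and in three dimensions the reaction term is then critical. We use an $L^2$ averaging estimate of the type in \cite{GLPS} to show that the field is below its a priori bound outside a small set. This closes the argument.

Section \ref{S2} reduces the problem to a Volterra equation, and Section \ref{S3} bounds $G$. Section \ref{S4} treats the characteristics. Sections \ref{S5} and \ref{S6} estimate the data and the reaction term. Section \ref{S7} proves the main results, and the Appendix contains four auxiliary proofs.

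\begin{notation}
We set $\jb x=1+|x|$ and fix $R\ge1$ with $\cO\subset B_R$. Implicit constants depend on $\mu$, $\cO$, $\delta$ and the fixed exponents. The exponent $N$ is arbitrarily large. For a function $g$ on $\Omega$ and $x\in\R^3$, let $[g]_q(x)=\|g\|_{L^q(\Omega\cap B(x,1))}$. A function $W\ge0$ on $\R^3$ is \emph{slowly varying} if $W(x)\approx W(y)$ for $|x-y|\le1$.
\end{notation}

\begin{notation}
For $t\ge1$ we write $m=\min(t,\jb x)$ and
\[
\Theta_{c,\gamma}(t,x)=t^{c-3}\Big(\frac tm\Big)^{\gamma}\jb{x/t}^{-4},\qquad\Pi(t,x)=t^{-3}\jb{x/t}^{-5}.
\]
Thus $m^{-a}\Theta_{c,\gamma}=\Theta_{c-a,\gamma+a}$, and $\|\Theta_{c,\gamma}(t)\|_{L^1}\approx t^c$ for $0\le\gamma<3$. The two terms in the bracket of \eqref{decay} are comparable to $\Theta_{0,0}$ and $\Theta_{-1,2}$.
\end{notation}

\section{Reduction to an equation for the density}\label{S2}
Let $\cH=(1-\Delta)^{-1}$ with the chosen boundary condition, and let $\e(x)=e^{-c|x|}$ for a small $c>0$. We use two classical facts: the Green function bounds $|\nabla_x^j\cH(x,y)|\lesssim|x-y|^{-1-j}\e(x-y)$ for $j\le2$, and the local $W^{2,q}$ estimates up to the boundary \cite{ADN}. They give, for $2\le q<\infty$,
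\begin{equation}\label{ell}
|\cH g|\lesssim\e*[g]_2,\qquad|\nabla\cH g|\lesssim\e*[g]_4,\qquad\|\cH g\|_{W^{2,q}(\Omega\cap B(x,3))}\lesssim\e*[g]_q(x).
\end{equation}
Moreover, $\nabla\cH$ is bounded on $L^1$ and $L^2$, and $\nabla\cH g$ is log-Lipschitz with local constant $\lesssim\e*[g]_\infty$. The same holds for $(a-\Delta)^{-1}$ with $a>1$. Since $\phi-A(\phi)$ is increasing, the maximum principle shows that the elliptic equation in \eqref{pert} has at most one bounded solution. Fix a small $c_0>0$. If $\|\rho\|_\infty\le c_0$, this solution exists by contraction, and $\|\phi\|_\infty\le2\|\rho\|_\infty$.

A measurable field $E$ is \emph{admissible} if it is bounded and log-Lipschitz in $x$, uniformly on bounded time intervals. A characteristic solves $\dot X=V$, $\dot V=E(s,X)$ in $\Omega$ and is reflected specularly at $\partial\Omega$. It is \emph{regular} if it meets $\partial\Omega$ finitely often in bounded time, always transversally. The next two lemmas are proved in the Appendix. The first is of a standard kind; compare \cite{MPPP}.

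\begin{lemma}\label{flow}
Let $E$ be admissible.

\noindent\emph{(i)} For each $t$, almost every $(x,v)$ is the value at time $t$ of a unique regular characteristic $(X(s),V(s))=\Phi_{s,t}(x,v)$. The maps $\Phi_{s,t}$ preserve Lebesgue measure.

\noindent\emph{(ii)} Let $E_k$ be admissible with uniform constants, and let $\int_s^tE_k(\tau,x)d\tau\to\int_s^tE(\tau,x)d\tau$ for all $s,t,x$. If $(x,v)$ lies on a regular characteristic of $E$, then $\Phi^k_{s,t}(x,v)\to\Phi_{s,t}(x,v)$ whenever $s$ is not a reflection time.
\end{lemma}

\begin{lemma}\label{escape}
There are $T_0,\eps_*>0$ such that no regular characteristic along which $|E|\le\eps_*$ and $\frac12\le|V|\le2$ stays in $\overline{B_R}$ during a time interval of length $T_0$.
\end{lemma}

A \emph{solution} is a pair $(f,\phi)$ such that $\rho$ and $\phi$ are bounded on bounded time intervals, $\phi$ solves the elliptic problem, and $\mu+f(t)=(\mu+f_0)\circ\Phi_{1,t}$. Since $\mu$ is invariant under reflections, the last condition reads
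\begin{equation}\label{rep}
f(t,x,v)=f_0(X(1),V(1))+\int_1^t\nabla\mu(V(s))\cdot\nabla\phi(s,X(s))\,ds .
\end{equation}
Let $(X^0,V^0)$ be the characteristic of the zero field through $(x,v)$ at time $t$. Define
\begin{align*}
K(t-s)g(x)&=\int\nabla\mu(V^0(s))\cdot\nabla g(X^0(s))\,dv,\qquad\mathcal I(t,x)=\int f_0(X(1),V(1))\,dv,\\
Q(t,x,v)&=\int_1^t\big(\nabla\mu(V)\cdot\nabla\phi(s,X)-\nabla\mu(V^0)\cdot\nabla\phi(s,X^0)\big)ds,\qquad\cR(t,x)=\int Q\,dv .
\end{align*}
Put $\sigma=\rho+A(\phi)$, so that $\phi=\cH\sigma$. Integrating \eqref{rep} in $v$ gives $\sigma=S+(K\cH)*\sigma$, where the convolution is in time and
\[
S=\mathcal I+\cR+A(\phi).
\]
By Lemma \ref{flow}, $K(t)\cH$ is uniformly bounded and strongly continuous on $L^1$ and $L^2$. Hence $G=\sum_{j\ge1}(K\cH)^{*j}$ converges and grows at most exponentially. Whenever $\sigma$ is locally bounded in time with values in $L^2$, we have
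\begin{equation}\label{volt}
\sigma(t)=S(t)+(G*S)(t),\qquad(G*S)(t)=\int_1^tG(t-s)S(s)\,ds .
\end{equation}

\section{Estimate of the resolvent $G$}\label{S3}
The goal of this section is the following bound.

\begin{theorem}\label{G}
Let $g\in L^2(\Omega)$ and $[g]_4\le\bar g$, where $\bar g$ is bounded and radial. Then, for $t\ge0$,
\[
|G(t)g|\lesssim(1+t+|\cdot|)^{-4}*\bar g .
\]
Moreover $\|G(t)\|_{L^1\to L^1}\lesssim(1+t)^{-1}$.
\end{theorem}

Let $\gamma_{x,\omega}(\ell)$ be the unit speed billiard ray from $x$ in the direction $\omega$, and set
\[
M_\ell g(x)=\frac1{4\pi}\int_{S^2}g(\gamma_{x,\omega}(\ell))\,d\omega .
\]
The unit speed flow acts on $L^2(\Omega\times S^2)$ as a unitary group $e^{i\ell\mathbb A}$. By reversibility, $M_\ell=J^*\cos(\ell\mathbb A)J$, where $J$ is the isometric inclusion of functions of $x$. So $M_\ell$ is symmetric and contracts every $L^p$. Also, $M_\ell g(x)$ depends only on the values of $g$ in $B(x,\ell)$.

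Let $w(u)=-4\pi u^2\mu_0'(u^2/2)$ and $\kappa_0=\int_0^\infty w$. The function $w$ is even, Schwartz, and positive for $u\ne0$. The speed is constant along $X^0$, so
\[
K(t)=\frac d{dt}\int_0^\infty w(u)M_{tu}\,du .
\]
For $\operatorname{Re}\lambda>0$, its Laplace transform is $\widehat K=\cB-\kappa_0$, where
\[
\cB(\lambda)=\lambda\int_0^\infty p(\lambda\ell)M_\ell\,d\ell,\qquad p(\zeta)=\int_0^\infty e^{-\zeta y}\psi(y)\,dy,\qquad\psi(y)=\frac{w(1/y)}y .
\]
Thus $\lambda^j\cB^{(j)}=\lambda\int_0^\infty b_j(\lambda\ell)M_\ell\,d\ell$ with $b_j=\zeta^{j-1}(\zeta p)^{(j)}$. For $\operatorname{Re}\zeta>0$ we have
\begin{equation}\label{bj}
|b_j(\zeta)|\lesssim\jb\zeta^{-N}\quad(j\ge0),\qquad|b_j(\zeta)|\lesssim|\zeta|^2\jb\zeta^{-N}\quad(j\ge4).
\end{equation}
Indeed, $\psi$ is flat at $0$ and $|\psi^{(i)}(y)|\lesssim\jb y^{-3-i}$. Each $b_j$ is the Laplace transform of a function with the same two properties, so integration by parts gives the first bound. For $j\ge4$, $(\zeta p)^{(j)}$ is the Laplace transform of $(-y)^j\psi'$, a symbol of order $j-4$. Splitting smoothly at $y=1/|\zeta|$ and integrating by parts in the tail, we find that it is $O(|\zeta|^{3-j})$ for $|\zeta|\le1$. This gives the second bound.

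Set $L(\lambda)=1-\Delta-\widehat K(\lambda)$, with form domain $H^1_0(\Omega)$ or $H^1(\Omega)$. All estimates below are uniform in $\operatorname{Re}\lambda>0$.

\begin{lemma}\label{coer}
We have $|(L(\lambda)g,g)|\gtrsim\|g\|_{H^1}^2$. In particular $L(\lambda)^{-1}$ is holomorphic and uniformly bounded on $L^2$.
\end{lemma}

\begin{proof}
By conjugation we may assume $\operatorname{Im}\lambda\ge0$. Let $m_g$ be the spectral measure of $\mathbb A$ at $Jg$. Then
\[
(Lg,g)=\|\nabla g\|_2^2+\int\big(1+a(\lambda/|\xi|)\big)dm_g(\xi),\qquad a(\zeta)=\int_0^\infty\frac{u^2w(u)}{\zeta^2+u^2}\,du=\frac12\int_\R\frac{uw(u)}{u+i\zeta}\,du,
\]
with $a(\infty)=0$. As a Cauchy transform of a Schwartz function, $a$ extends continuously to the closed first quadrant and to $\infty$. It is positive on $[0,\infty)$. Elsewhere in the quadrant $\operatorname{Im}a<0$; on the imaginary axis this is the Plemelj formula $\operatorname{Im}a(iy)=-\frac\pi2yw(y)$.

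The range of $1+a$ is therefore a compact subset of $[1,\infty)\cup\{\operatorname{Im}<0\}$. For $\vartheta<\pi/2$ close enough to $\pi/2$, it follows that $\operatorname{Re}(e^{i\vartheta}(1+a))\ge c>0$. Hence $\operatorname{Re}e^{i\vartheta}(Lg,g)\ge\cos\vartheta\|\nabla g\|_2^2+c\|g\|_2^2$, and the Lax--Milgram lemma applies.
\end{proof}

Let $T=\max(1,1/|\lambda|)$ and
\[
k(x)=T^{-1}\jb x^{-2}\jb{x/T}^{-10},\qquad h(x)=h_T(x)=T^{-3}\jb{x/T}^{-4},\qquad\cM=|\lambda|\int_0^\infty\jb{|\lambda|\ell}^{-20}M_\ell\,d\ell .
\]
By \eqref{bj}, $|\lambda^j\cB^{(j)}g|\lesssim\cM|g|$. The kernels are radially decreasing, doubling and of bounded mass. By Peetre's and Young's inequalities,
\begin{equation}\label{alg}
(\e+k)*k\lesssim k,\qquad(\e+k+h)*h\lesssim h,\qquad k^{*4}\lesssim h .
\end{equation}

\begin{lemma}\label{rays}
If $W$ is slowly varying, then
\begin{equation}\label{ray1}
\cM W\lesssim k*W+k\,\sup_{\omega\in S^2}\int_0^\infty\jb{\ell/T}^{-10}W(\ell\omega)\,d\ell .
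\end{equation}
If $W$ is also radial, then $\cM W\lesssim k*W$, and $|\lambda^j\cB^{(j)}g|\lesssim h*W$ for $j\ge4$ and $|g|\le W$.
\end{lemma}

\begin{proof}
If $|\lambda|\ge1$, then $T=1$ and $k\le h$. All claims follow from $\sup_{B(x,\ell)}W\lesssim\jb\ell^{12}k*W(x)$.

Let $|\lambda|<1$. In polar coordinates, the parts of the rays before their first reflection contribute $\lesssim k*W$. The directions in which the ray meets $\cO$ have area $\lesssim\jb x^{-2}$. By Lemma \ref{escape}, such a ray spends a length at most $T_0$ in $B_R$, and then follows a half-line which starts on $\partial B_R$. So after the first reflection
\[
\ell=|x|+|\gamma_{x,\omega}(\ell)|+O(1).
\]
On that half-line, $W$ is comparable to its values on the parallel half-line from the origin. This proves \eqref{ray1}.

If $W$ is radial, the supremum in \eqref{ray1} is $\lesssim\int\jb y^{-2}\jb{y/T}^{-10}W(y)dy$, and $k(x)\jb y^{-2}\jb{y/T}^{-10}\le k(x-y)$. For $j\ge4$, \eqref{bj} provides the extra factor $(\ell/T)^2$. The parts before reflection then give $h*W$. After reflection $\ell\lesssim\jb x\jb{\gamma_{x,\omega}(\ell)}$, so those parts give $h(x)\int\jb{y/T}^{-4}W(y)dy\le h*W(x)$.
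\end{proof}

We say that an operator $P$ is \emph{dominated} by a slowly varying radial kernel $k'$ if $|Pg|\lesssim k'*\bar g$ whenever $g\in L^2$ and $[g]_2\le\bar g$ with $\bar g$ bounded and radial. Since $k'*\bar g$ is again radial and slowly varying, a product of operators is dominated by the convolution of their kernels.

\begin{lemma}\label{Linv}
$L(\lambda)^{-1}$ is dominated by $\e+k+h$.
\end{lemma}

\begin{proof}
Let $\cH'=(1+\kappa_0-\Delta)^{-1}$. Then
\[
L^{-1}g=\sum_{j=0}^3\cH'(\cB\cH')^jg+g_2,\qquad g_2=L^{-1}g_1,\qquad g_1=(\cB\cH')^4g .
\]
By \eqref{ell} and Lemma \ref{rays}, $\cB\cH'$ is dominated by $k$. So the sum is $\lesssim(\e+k)*\bar g$, and $|g_1|\lesssim H:=h*\bar g$. We must show that $|g_2|\lesssim H$. Note that $H(y)\le\jb{(x-y)/T}^4H(x)$.

\textbf{(1)} Let $\varpi=(1+\eta^2|x-x_0|^2/T^2)^{-3}$ with $0<\eta<1$. Then $|\nabla\varpi|\lesssim\eta\varpi$, and $|\varpi(x)-\varpi(y)|\lesssim\eta\jb{|\lambda|\ell}^8\varpi(y)$ for $|x-y|\le\ell$. Hence
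\[
(Lg_2,\varpi^2g_2)=(L\varpi g_2,\varpi g_2)+O(\eta)\|\varpi g_2\|_{H^1}^2 .
\]
For a small fixed $\eta$, Lemma \ref{coer} gives $\|\varpi g_2\|_2\lesssim\|\varpi g_1\|_2\lesssim T^{3/2}H(x_0)$. Thus $W=|g_2|$ satisfies
\begin{equation}\label{P}
\|W\|_{L^2(B(x_0,T))}\lesssim T^{3/2}H(x_0)\qquad\text{for all }x_0\in\R^3 .
\end{equation}

\textbf{(2)} Let $\cN W=\e*[\cM W]_2$. This operator is monotone and subadditive, its values are slowly varying, and $\cN H\lesssim H$. Both $\cN$ and convolution with $k$ preserve \eqref{P}. Since $g_2=\cH'(g_1+\cB g_2)$, we have $|g_2|\lesssim H+\cN|g_2|$, and therefore $|g_2|\lesssim H+\cN^6|g_2|$.

Let $W$ be slowly varying and satisfy \eqref{P}. By the Cauchy--Schwarz inequality, the supremum in \eqref{ray1} is $\lesssim T^{1/2}\|\jb{\cdot/T}^{-9}W\|_2\lesssim T^2H(0)$. So
\[
\cN W\lesssim k*W+W_0,\qquad W_0:=T^2H(0)\,k .
\]
Since $k*k\lesssim T^{-2}\jb x^{-1}\jb{x/T}^{-10}$, the Cauchy--Schwarz inequality also gives $k*k*W\lesssim H$. The function $W_0$ is radial, so $\cN W_0\lesssim W_0$ and
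\[
\cN^3W_0\lesssim T^2H(0)k^{*4}\lesssim T^{-1}H(0)\jb{x/T}^{-4}\le H .
\]
Hence $\cN^2W\lesssim H+W_0$ and $\cN^5W\lesssim H$. We conclude by taking $W=\cN|g_2|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{G}]
For $t\le1$, \eqref{ell} gives $|K(t)\cH g|\lesssim h_1*\bar g$. Both claims then follow from the series for $G$.

Let $t\ge1$. For large $\operatorname{Re}\lambda$ we have $\widehat G=\widehat KL^{-1}$, and this extends holomorphically to $\operatorname{Re}\lambda>0$. Since $\widehat G'=(1+\widehat G)\cB'L^{-1}$, the operator $\lambda^{10}\widehat G^{(10)}$ is a linear combination of products
\[
(1+\widehat G)\prod_i\big(\lambda^{j_i}\cB^{(j_i)}L^{-1}\big),\qquad j_i\ge1,\qquad\sum_ij_i=10 .
\]
By Lemmas \ref{rays} and \ref{Linv}, each factor in the product over $i$ is dominated by $k+h$, and by $h$ if $j_i\ge4$. Either some $j_i\ge4$, or there are at least four such factors. So $\lambda^{10}\widehat G^{(10)}$ is dominated by $h_T$, by \eqref{alg}. It is also uniformly bounded on $L^2$, which allows us to shift the contour:
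\[
t^{10}G(t)=\frac1{2\pi i}\int_{\operatorname{Re}\lambda=1/t}e^{\lambda t}\,\widehat G^{(10)}(\lambda)\,d\lambda .
\]
On this line $T\le t$ and $h_T\le(t|\lambda|)^3h_t$. Therefore
\[
|G(t)g|\lesssim t^{-7}\int_{\operatorname{Re}\lambda=1/t}|\lambda|^{-7}|d\lambda|\;h_t*\bar g\lesssim t^{-1}h_t*\bar g=(t+|\cdot|)^{-4}*\bar g .
\]
Taking $\bar g$ constant in Lemma \ref{Linv} bounds $L^{-1}$ in the $L^\infty$ norm. It equals its transpose, so it is bounded on $L^1$. Hence $\|\widehat G^{(10)}\|_{L^1\to L^1}\lesssim|\lambda|^{-10}$, and the same integral gives $\|G(t)\|_{L^1\to L^1}\lesssim t^{-1}$.
\end{proof}

Together with Lemma \ref{conv1} of the Appendix, this gives:

\begin{corollary}\label{GS}
Let $c>-1$ and $0<\gamma<3$. If $[S]_4\le\Theta_{c,\gamma}$ on $[1,t_*]$, then $|G*S|\lesssim\log(1+m)\Theta_{c,\gamma}$ on $[1,t_*]$.
\end{corollary}

\section{Estimates for characteristics}\label{S4}
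It suffices to prove Theorem \ref{main} with $t^{C\delta}$ in place of $t^\delta$, for an absolute constant $C$ and all small $\delta$. So we take $\delta$ smaller than an absolute constant, and we set
\[
\delta'=\delta/10,\qquad\theta=1-\delta',\qquad\alpha=100\delta,\qquad\Lambda_a=\Theta_{a,1+a},\qquad\Lambda=\Lambda_\delta .
\]
We write $P\lessapprox P'$ if $P\lesssim t^{C\delta}P'$ with an absolute constant $C$. For $0<a\le\delta$,
\begin{equation}\label{Lam}
\Lambda_a(s,y)\approx\frac{s^{1+a}}{(s+|y|)^{3-a}\jb y^{1+a}}\le\frac{s^{-2+2a}}{\jb y^{1+a}} .
\end{equation}
We measure the field by a pointwise H\"older quotient, as in \cite{HNX}:
\[
\D\phi(x)=|\nabla\phi(x)|+\sup_{y\in\Omega,\ 0<|y-x|\le1}\frac{|\nabla\phi(y)-\nabla\phi(x)|}{|y-x|^\theta}.
\]
In Sections \ref{S4}--\ref{S6} we consider a solution that satisfies
\begin{equation}\label{H}
|\phi|+\D\phi\le\eps\Lambda\quad\text{on }[1,t_*]\times\Omega,
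\end{equation}
where $\eps\ge\epsilon$ is small in terms of $\delta$. No constant depends on $t_*$ or $\eps$. Since $\int_1^{t_*}\|E\|_\infty ds\lesssim\eps$, we have $\jb{V}\approx\jb v$, and \eqref{rep} gives $\|\rho\|_\infty+\|\sigma\|_\infty\lesssim\eps$.

Fix $t\le t_*$ and a point $(x,v)$ on a regular characteristic, with $v\neq0$. Set
\[
u=|v|,\qquad z=x-tv,\qquad\bar X(s)=z+sv,\qquad r=(R+4)\max(1,u^{-4\delta}).
\]
We call $v$ \emph{good} if $|\bar X|>r$ on $[1,t]$, and \emph{bad} otherwise. For good $v$ we have $X^0=\bar X$.

\begin{proposition}\label{char}
\emph{(i)} If $|\bar X|\ge r$ on $[s_1,t]$, then $X$ has no reflection on this interval, and there
\[
|X-\bar X|,\ |V-v|\ \le\int_{s_1}^ts\,\D\phi(s,\bar X(s))\,ds\le1 .
\]
\emph{(ii)} For all $s,s'\in[1,t]$,
\begin{equation}\label{EZ}
u|s-s'|\lesssim r+|X(s)|+|X(s')|,\qquad\jb z\lesssim r+|X(s)|+us .
\end{equation}
\emph{(iii)} For $0<a\le\delta$ and $j=0,1$,
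\begin{equation}\label{line}
\int_1^ts^j\Lambda_a(s,X(s))\,ds\lesssim r^6\jb v^3\jb z^{j-2+2a}\jb{z/t}^{-2}.
\end{equation}
Statements \emph{(ii)} and \emph{(iii)} also hold for $X^0$ and $\bar X$.
\end{proposition}

\begin{proof}
(i) Let $s_2$ minimize $|\bar X|$ on $[s_1,t]$. By \eqref{Lam} and rearrangement, the integral is at most
\[
C\eps\int_0^\infty s^{-1+2\delta}(r+u|s-s_2|)^{-1-\delta}ds\lesssim\eps\,r^{-1+\delta}u^{-2\delta}\lesssim\eps .
\]
As long as $|X-\bar X|\le1$, there is no reflection and $|E(s,X)|\le\D\phi(s,\bar X)$. The claim follows by continuity from
\begin{equation}\label{Y}
X(s)-\bar X(s)=\int_s^t(\tau-s)E(\tau,X(\tau))\,d\tau .
\end{equation}

(ii) Let $s_0=\max(1,u^{-1/(1-\delta)})$. For $s\ge s_0$, \eqref{Lam} gives $\jb X^{1+\delta}|E(s,X)|\lesssim\eps u^2$. Suppose $t>s_0$, and let $I\subset[s_0,t]$ be the largest interval ending at $t$ on which $u/2\le|V|\le2u$. On $I\cap\{|X|>R\}$,
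\[
(|X|^2)''=2|V|^2+2X\cdot E\ge u^2/4 .
\]
Hence $I\cap\{|X|\le R\}$ is an interval, possibly empty. By Lemma \ref{escape}, after rescaling time by $u$, its length is at most $T_0/u$. If $s_2$ minimizes $|X|$ on $I$, uniform convexity now gives $u|s-s_2|\lesssim\jb{X(s)}$ on $I$. Therefore
\[
\big||V|-u\big|\lesssim\eps u^2\int_I\jb X^{-1-\delta}ds\lesssim\eps u\quad\text{on }I,
\]
and so $I=[s_0,t]$.

If $s_0>1$, then $|V(s)|\lesssim u+s^{-1+2\delta}$ for $s\le\min(s_0,t)$. This part of the path has length $\lesssim us_0+s_0^{2\delta}\lesssim r$. Since also $us_0\lesssim r$, the first inequality in \eqref{EZ} follows.

For good $v$, the second inequality follows from (i). For bad $v$, let $s_1$ be the last time at which $|\bar X|\le r$. Then $|X(s_1)|\le r+1$ by (i), and $|z|\le r+us+u|s-s_1|$. We apply the first inequality with $s'=s_1$.

(iii) Let $D=\jb z/r$. By \eqref{EZ}, $\jb{X(s)}\gtrsim D$ for $s\le cD/u$, with a small $c>0$. By \eqref{Lam}, these times contribute at most a constant times
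\[
\int_0^{\min(t,cD/u)}\frac{s^{j+1+a}\,ds}{(s+D)^{3-a}D^{1+a}}\lesssim(1+u^{-2a})D^{j-2+a}\jb{D/t}^{-2}.
\]
Next, \eqref{EZ} with $s'$ a minimum point of $|X|$ gives
\begin{equation}\label{soj}
\int_1^t\jb X^{-1-a}ds\lesssim r/u .
\end{equation}
So the times $s\ge cD/u$ contribute $\lesssim(D/u)^{j-2+2a}r/u\lesssim r^2\jb vD^{j-2+2a}$. Such times exist only if $\jb{D/t}\lesssim\jb v$. Replacing $D$ by $\jb z/r$ gives \eqref{line}.

Finally, $X^0$ is the case $\phi=0$, and \eqref{EZ} is obvious for $\bar X$.
\end{proof}

Powers of $r$ and $\jb v$ will be absorbed in the weight
\[
\nu(v)=(1+u^{-\alpha})\jb v^{-10}\gtrsim r^{25}\jb v^{-10}.
\]

\section{Contribution of the initial data}\label{S5}
\begin{proposition}\label{init}
We have $|\mathcal I|\lesssim\epsilon(t/m)^\alpha\Pi$ and $|A(\phi)|\lesssim\eps^2\Pi$.
\end{proposition}

\begin{proof}
By \eqref{EZ}, $\jb z\lesssim r(\jb{X(1)}+\jb v)$. So \eqref{data} gives
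\begin{equation}\label{f0}
|f_0(X(1),V(1))|\lesssim\epsilon\,\nu(v)\jb z^{-5}.
\end{equation}
We apply Lemma \ref{conv2} of the Appendix with $Z=c=1$. The second bound follows from $|A(\phi)|\lesssim\phi^2$ and $\Lambda\lesssim t^{-2+2\delta}\jb{x/t}^{-4}$.
\end{proof}

\section{Contribution of the reaction term}\label{S6}
For every $v$, \eqref{H} and \eqref{line} give
\begin{align}
|Q|&\lesssim\eps\jb v^{-N}\int_1^t\big(\Lambda(s,X)+\Lambda(s,X^0)\big)\min\big(1,|X-X^0|+|V-V^0|\big)^\theta ds\label{Q0}\\
&\lesssim\eps\jb v^{-N}r^6\jb z^{-2+2\delta}.\label{Q1}
\end{align}
Let $I_j=\eps^{-1}\int_1^ts^j\D\phi(s,\bar X(s))\,ds$. For good $v$, Proposition \ref{char} gives the better bound
\begin{equation}\label{Q2}
|Q|\lesssim\eps\jb v^{-N}I_0I_1^\theta\lesssim\eps\,\nu(v)\jb z^{-3+5\delta}\jb{z/t}^{-3}.
\end{equation}
Let $Z_0=t^{1/100}$. We write $\cR=\cR_{\rm bad}+\cR_{\rm near}+\cR_{\rm far}$. The three terms integrate $Q$ over the bad $v$, the good $v$ with $|z|\le Z_0$, and the good $v$ with $|z|>Z_0$.

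\begin{lemma}\label{crude}
We have
\[
|\cR_{\rm bad}|\lesssim\eps\Big(\Big(\frac tm\Big)^\alpha+\frac{t^{1+2\delta}}{m^2}\Big)\Pi,\qquad|\cR_{\rm near}|\lesssim\eps t^{\delta/20}\Big(\frac tm\Big)^\alpha\Pi,\qquad|\cR_{\rm far}|\lesssim\eps t^{5\delta}\Big(\frac tm\Big)^\alpha\Pi .
\]
\end{lemma}

\begin{proof}
The last two bounds follow from \eqref{Q2} and Lemma \ref{conv2}, with $Z=Z_0$ and $Z=t$. For the first we use \eqref{Q1}.

If $ut\le|x|/2$, then $|\bar X|\ge|x|/2$ on $[1,t]$, so a bad $v$ has $\jb x\lesssim r$. These velocities contribute
\[
\lesssim\eps\jb x^{-8}\int_{u\le|x|/t}\nu\,dv\lesssim\eps\jb x^{-8}(m/t)^{3-\alpha}\lesssim\eps(t/m)^\alpha\Pi .
\]
For a given speed, the bad directions have area $\lesssim r^2\jb x^{-2}$, and $|z|\ge|ut-|x||$. So the remaining velocities contribute at most
\begin{equation}\label{badint}
C\eps\jb x^{-2}\int_{|x|/(2t)}^\infty u^2\nu(u)\jb{ut-|x|}^{-2+2\delta}du .
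\end{equation}
Where $ut\le2\jb x$, we have $u^2\nu\lesssim(\jb x/t)^2(t/m)^\alpha\jb{x/t}^{-5}$, and the last factor has integral $\lesssim1/t$. This gives $\eps(t/m)^\alpha\Pi$. Where $ut\ge2\jb x$, the last factor is $\lesssim(ut)^{-2+2\delta}$. This gives $\eps\jb x^{-2}t^{-2+2\delta}\jb{x/t}^{-5}$.
\end{proof}

The loss $t^{5\delta}$ in $\cR_{\rm far}$ exceeds the loss $t^\delta$ allowed in \eqref{H}. We remove it in three steps. The first is a gain on average.

\begin{lemma}\label{L1}
$\|\cR_{\rm far}(t)\|_{L^1}\lesssim\eps t^{-1/250}$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, with $\chi=0$ on $B_{R+1}$ and $\chi=1$ outside $B_{R+2}$. For all $(z,v)$, set
\[
Y(s,z,v)=-\int_s^t(\tau-s)\nabla(\chi\phi)(\tau,z+\tau v)\,d\tau .
\]
Its Fourier transform in $z$ is $-i\xi\int_s^t(\tau-s)\widehat{\chi\phi}(\tau,\xi)e^{i\tau\xi\cdot v}d\tau$. We apply Plancherel's theorem in $z$, and then in the component of $v$ along $\xi$. Since $\|\Lambda(\tau)\|_2\lesssim\tau^{-3/2+\delta}$, we get
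\begin{equation}\label{xray}
\iint\jb v^{-N}|Y|^2dz\,dv\lesssim\int_s^t\tau^2\|\chi\phi(\tau)\|_{\dot H^{1/2}}^2d\tau\lesssim t^{2\delta}.
\end{equation}
For good $v$, \eqref{Y} gives $|X-\bar X-Y|\le I_1^{1+\theta}$, and $|V-v|\le I_0$. Also $|Y|^\theta\le t^\delta|Y|+t^{-3/2}$. Hence
\[
|Q|\lesssim\eps\jb v^{-N}\Big(I_0^2+I_0I_1^{\theta(1+\theta)}+\int_1^t\Lambda(s,z+sv)\big(t^\delta|Y|+t^{-3/2}\big)ds\Big).
\]
We integrate over $\{|z|>Z_0\}$, using $dx\,dv=dz\,dv$. By \eqref{line}, the first two terms are $\lesssim\eps\nu\jb z^{-7/2}$, so they contribute $\lesssim\eps Z_0^{-1/2}$. The term with $t^{-3/2}$ contributes $\lesssim\eps t^{-1/2+\delta}$.

For the term with $Y$, note that $\Lambda(s,y)\lesssim t^{2\delta}s(s+|y|)^{-3}\jb y^{-1}$. For $y=z+sv$ and $|z|>Z_0$ we have $s+|y|\ge\max(s,Z_0/\jb v)$. Thus
\[
\iint_{|z|>Z_0}\jb v^{-N}\Lambda(s,z+sv)^2dz\,dv\lesssim t^{4\delta}(s+Z_0)^{-3}.
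\]
By \eqref{xray} and the Cauchy--Schwarz inequality, this term contributes $\lesssim\eps t^{4\delta}Z_0^{-1/2}$.
\end{proof}

The second step passes this gain through the resolvent. We use a maximal function bound for difference quotients, as in \cite{CDL}.

\begin{lemma}\label{split}
Let $\eta=1/2000$. There is a function $b$ with $0\le b\le\Lambda$ and $\|b(t)\|_{L^1}\lesssim t^{-\eta}$ such that
\[
\D\phi\lesssim\eps(\Lambda_{\delta'}+b)\qquad\text{for }|x|\ge R+4 .
\]
\end{lemma}

\begin{proof}
By Proposition \ref{init} and Lemma \ref{crude}, we can write $S=S_1+S_2$ with
\[
|S_1|\lesssim\eps\Theta_{\delta/20,1},\qquad|S_2|\lesssim|\cR_{\rm far}|+\eps\Theta_{2\delta-1,2}\lesssim\eps\Theta_{5\delta,1}.
\]
By Lemma \ref{L1}, $\|S_2\|_1\lesssim\eps t^{-1/250}$. Let $\sigma_i=S_i+G*S_i$ and $\phi_i=\cH\sigma_i$, so that $\phi=\phi_1+\phi_2$ by \eqref{volt}. Theorem \ref{G} and Corollary \ref{GS} give
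\[
|\sigma_1|\lesssim\eps\Lambda_{\delta'},\qquad|\sigma_2|\lesssim\eps\Theta_{6\delta,1},\qquad\|\sigma_2\|_1\lesssim\eps t^{-1/300}.
\]
By \eqref{ell} with $q=3/\delta'$ and Sobolev embedding, $\D\phi_1\lesssim\eps\Lambda_{\delta'}$. For $|x|\ge R+4$, Morrey's inequality gives
\[
\D\phi_2(x)\lesssim|\nabla\phi_2(x)|+\sup_{0<d\le2}\Big(\fint_{B(x,d)}|\nabla^2\phi_2|^4\Big)^{1/4}.
\]
By the maximal theorem in $L^{5/4}$ and \eqref{ell}, the $L^5$ norm of $\mathbf 1_{|x|\ge R+4}\D\phi_2$ on $B(x_0,1)$ is $\lesssim\e*[\sigma_2]_5(x_0)$. Integrating in $x_0$ and using H\"older's inequality, we obtain
\[
\|\D\phi_2\|_{L^1(|x|\ge R+4)}\lesssim\|[\sigma_2]_5\|_1\lesssim\|\sigma_2\|_1^{1/5}\|\eps\Theta_{6\delta,1}\|_1^{4/5}\lesssim\eps t^{-\eta}.
\]
In view of \eqref{H}, we can take $b=\mathbf 1_{|x|\ge R+4}\min(\Lambda,\D\phi_2/\eps)$.
\end{proof}

The third step returns to pointwise bounds.

\begin{proposition}\label{point}
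$|\cR|\lesssim\eps\jb x^{-\delta/2}\Lambda$.
\end{proposition}

\begin{proof}
Since $\jb x\approx m\jb{x/t}$, we have
\[
\jb x^{-\delta/2}\Lambda\gtrsim t^{1+2\delta}m^{-1-3\delta/2}\jb{x/t}^{1/2}\Pi\ge t^{\delta/2}(t/m)\jb{x/t}^{1/2}\Pi .
\]
So Lemma \ref{crude} suffices for $\cR_{\rm bad}$ and $\cR_{\rm near}$. It also suffices for $\cR_{\rm far}$, unless $t$ is large and
\[
t^{1-10\delta}\le\jb x\le2t^{1+10\delta}.
\]
In that region $t^{-3}\lessapprox\Pi$. Put $c=\eta/800$. As $\delta\ll c$, we may neglect all contributions that are $\lessapprox\eps t^{-3-c}$.

The velocities with $u\ge t^\delta$ are negligible because of the factor $\jb v^{-N}$. Those with $u\le t^{-c}$ have $|z|\ge|x|/2$, so they are negligible by \eqref{Q2}. For the remaining ones, $r\lessapprox1$ and $\jb z\lessapprox t$. By Lemma \ref{split}, $I_j\lesssim I_j'+I_j''$, where
\[
I_j'=\int_1^ts^j\Lambda_{\delta'}(s,\bar X)\,ds,\qquad I_j''=\int_1^ts^jb(s,\bar X)\,ds .
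\]
Thus $I_0I_1^\theta\lesssim I_0'(I_1')^\theta+I_0''I_1^\theta+I_0'(I_1'')^\theta$. By \eqref{line} with $a=\delta'$ and Lemma \ref{conv2}, the first term contributes $\lesssim\eps t^{\delta/2}(t/m)^\alpha\Pi$, which is acceptable. The other two terms are
\[
\lessapprox\jb z^{-1}I_0''+\jb z^{-2}I_1''+t^{-3/2}\jb z^{-2}.
\]
The last of these has integral $\lessapprox t^{-7/2}$ in $v$. It remains to bound $\int\jb z^{-1-j}I_j''\,dv$ for $j=0,1$. We split the time integral in $I_j''$ into three ranges.

\textbf{(1)} $s\ge t^{2c}\jb z$. By $b\le\Lambda$, \eqref{Lam} and \eqref{soj}, this part of $I_j''$ is $\lessapprox(t^{2c}\jb z)^{j-2}/u\le t^{-c}\jb z^{j-2}$. Since $\int\jb z^{-3}dv\lessapprox t^{-3}$ over our set of velocities, it is negligible.

\textbf{(2)} $s\ge t-t^{1-c}$. Here $|\bar X(s)|\ge|x|/2$, so $b\lessapprox t^{-3}$. This part of $I_j''$ is $\lessapprox t^{j-2-c}\lessapprox t^{-c}\jb z^{j-2}$, and it is negligible as well.

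\textbf{(3)} The remaining $s$. Since $s\le t^{2c}\jb z$ and $|z|>Z_0$, we have $\jb z^{-1-j}s^j\lesssim t^{4c}(s+Z_0)^{-1}$. Moreover
\[
\int b(s,x-(t-s)v)\,dv\le(t-s)^{-3}\|b(s)\|_1\lesssim t^{-3+3c}s^{-\eta}.
\]
The total is $\lesssim t^{-3+7c}\int_1^\infty s^{-\eta}(s+Z_0)^{-1}ds\lesssim t^{-3+7c}Z_0^{-\eta}=t^{-3-c}$.
\end{proof}

The factor $\jb x^{-\delta/2}$ makes $\cR$ small far from the obstacle. Near the obstacle we use a soft argument.

\begin{proposition}\label{soft}
For each $R_1$ we have $\|\cR(t)\|_{L^1(\Omega\cap B_{R_1})}\le o(1)\,\eps t^{-2+2\delta}$. Here $o(1)\to0$ as $\eps\to0$, uniformly in $t\le t_*$ and in the solution.
\end{proposition}

\begin{proof}
Constants may depend on $R_1$. We use \eqref{Q0} and split the time integral at $t-T_1$, with $T_1$ large.

Let $\tilde u=\min(1,u/r)$. By \eqref{EZ} with $s'=t$, we have $\jb{X(s)}\gtrsim\tilde u(t-s)$, and the same holds for $X^0$. If $t>T_1$, then \eqref{Lam} bounds the integral of $\Lambda(s,X)$ over $t/2\le s\le t-T_1$ by $Ct^{-2+2\delta}\tilde u^{-1-\delta}T_1^{-\delta}$. It bounds the integral over $s\le t/2$ by $C(\tilde ut)^{-2+\delta}$. Since $\tilde u^{-2}\jb v^{-N}$ is integrable in $v$, the times $s\le t-T_1$ contribute $\lesssim T_1^{-\delta}\eps t^{-2+2\delta}$.

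For $s\ge t-T_1$ we have $\Lambda(s,\cdot)\le C(T_1)t^{-2+2\delta}$. So it suffices to show that, for fixed $T_1$,
\[
\int_{\Omega\cap B_{R_1}}\int\jb v^{-N}\int_{\max(1,t-T_1)}^t\min\big(1,|X-X^0|+|V-V^0|\big)^\theta ds\,dv\,dx\longrightarrow0
\]
along every sequence of solutions and times $t$ with $\eps\to0$. After translating $t$ to $0$, the curve $X^0$ does not depend on the sequence, and the fields tend to $0$ uniformly. The claim follows from Lemma \ref{flow}(ii) and dominated convergence.
\end{proof}

For a convex obstacle, the two flows can be compared quantitatively.

\begin{proposition}\label{convex}
If $\cO$ is convex, then $|\cR|\lessapprox\eps\Pi$.
\end{proposition}

\begin{proof}
By Lemma \ref{crude}, we only need to treat $\cR_{\rm bad}$ for large $t$ and $\jb x\le\sqrt t$. Put $Z=ut$. The proof of that lemma, in particular \eqref{badint}, shows that the speeds with $Z\le t^{10\delta}\jb x$ contribute $\lessapprox\eps t^{-3}$. So do those with $u\ge t^\delta$. For the other speeds, $r\lesssim t^{4\delta}$ and $\jb z\approx Z$. Writing $\omega=-v/u$, we claim that
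\begin{equation}\label{claim}
\int_{S^2}|Q|\,d\omega\lessapprox\eps Z^{-3}.
\end{equation}
This suffices, since $\int Z^{-3}u^2du\lessapprox t^{-3}$ over these speeds.

Parametrize the characteristics backward by $\ell=u(t-s)$. By \eqref{EZ}, all reflections of $X$ and $X^0$ occur for $\ell\le\ell_0=Ct^{4\delta}\jb x$, and $\ell_0\le Z/2$. By \eqref{Lam} and \eqref{soj}, the total impulse of the field on $[0,\ell_0]$, in this parametrization, is at most
\[
u^{-1}\int_{t/2}^t|E(s,X)|\,ds\le\beta:=t^{6\delta}Z^{-2}.
\]
So until its first reflection, $X$ stays within $\beta\ell$ of $x+\ell\omega$ for $\ell\le\ell_0$. Let $\mathcal C\subset S^2$ be the set of directions in which the half-line from $x$ meets $\cO$. It is spherically convex.

\textbf{(1)} If $\operatorname{dist}(\omega,\mathcal C)>2\beta$, neither curve is reflected. Then \eqref{Y} and \eqref{line} give $|X-X^0|+|V-V^0|\lessapprox1/Z$, so $|Q|\lessapprox\eps Z^{-3}$ by \eqref{Q0}. The other directions outside $\mathcal C$ have area $O(\beta)$, and for them \eqref{Q1} suffices.

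\textbf{(2)} Let $\omega\in\mathcal C$. Let $y=x+\ell_1\omega$ be the first point of $\partial\cO$ on the half-line, and set $\kappa=|\omega\cdot n(y)|$ and $d=\beta\jb x$. We show that
\begin{equation}\label{Qconv}
|Q|\lessapprox\eps Z^{-2}\min\Big(1,\frac{\jb x}{Z\kappa}\Big).
\end{equation}
Let $C_1$ be a large constant. If $\kappa^2\le C_1d$, then $Z\kappa\lessapprox\jb x$, and \eqref{Qconv} follows from \eqref{Q1}.

Let $\kappa^2>C_1d$. The obstacle lies on one side of its tangent plane at $y$, and it contains a tangent ball at $y$ of fixed radius. Hence $X$ is first reflected at $\ell=\ell_1+O(d/\kappa)$. Its reflection point, normal and outgoing direction differ from those of $X^0$ by $O(d/\kappa)$, which is at most $\kappa/4$. The remaining impulse on $[0,\ell_0]$ is at most $\beta\le\kappa/4$. So $X$ stays above the tangent plane at its reflection point for $\ell\le\ell_0$, and each curve is reflected exactly once.

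Except between the two reflection times, we therefore have
\[
|X-X^0|+|V-V^0|\lesssim\frac{Zd}\kappa+\int_1^ts|E(s,X)|\,ds\lessapprox\frac{\jb x}{Z\kappa}.
\]
The exceptional time interval has length $\lesssim d/(\kappa u)$, and $\Lambda\lessapprox t^{-2}$ on it. It adds $\lessapprox\eps Z^{-2}ud/\kappa$ to \eqref{Q0}. Together with \eqref{Q1}, this proves \eqref{Qconv}.

\textbf{(3)} On $\mathcal C$ we have $d\omega/\kappa=|x-y|^{-2}dS(y)$. The integral of this measure over $\{|x-y|\ge1/Z\}$ is $\lesssim\jb x^{-2}\log Z$. If $|x-y|<1/Z$, then $\jb x\lesssim1$, and $n(y)$ is within $C/Z$ of a fixed vector $n_0$. So $\kappa\ge|\omega\cdot n_0|-C/Z$, and the minimum in \eqref{Qconv} has integral $\lesssim Z^{-1}\log Z$ over these directions. This proves \eqref{claim}.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{scat}}\label{S7}
\begin{proof}[Proof of Theorem \ref{main}]
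\textbf{(1) Improvement of \eqref{H}.} Assume \eqref{H} and let $q=3/\delta'$. For $|x|\ge R_1$, Proposition \ref{point} gives
\[
[\cR]_q\lesssim\eps R_1^{-\delta/4}\jb x^{-\delta/4}\Lambda .
\]
For $|x|\le R_1$, $\Lambda$ is comparable to $t^{-2+2\delta}$, and we interpolate between Propositions \ref{point} and \ref{soft}. Choosing first $R_1$ large and then $\eps$ small, we get $[\cR]_q\le o(1)\eps\,m^{-\delta/4}\Lambda$. With Proposition \ref{init},
\[
[S]_q\lesssim(\epsilon+o(1)\eps)\,m^{-\delta/4}\Lambda=(\epsilon+o(1)\eps)\,\Theta_{3\delta/4,\,1+5\delta/4}.
\]
The factor $m^{-\delta/4}$ absorbs the logarithm in Corollary \ref{GS}. So \eqref{volt} gives $[\sigma]_q\lesssim(\epsilon+o(1)\eps)\Lambda$. By \eqref{ell},
\[
\mathcal E(t):=\sup_x\frac{|\phi|+\D\phi}{\Lambda}\le C_2(\epsilon+o(1)\eps),\qquad t\le t_* .
\]
We may assume that $C_2\ge1$ and $\mathcal E(1)\le C_2\epsilon$. Take $\eps=4C_2\epsilon$. For small $\epsilon_0$, the bound $\mathcal E\le\eps$ on $[1,t_*]$ then implies $\mathcal E\le\eps/2$ there.

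\textbf{(2) Continuity.} Consider any solution, and suppose that $\|\rho\|_\infty\le c_0$ on $[1,t_1]$. Let $\varpi_j=\min(\jb x,j)^5$. Since $A(\phi)=O(c_0|\phi|)$, \eqref{ell} gives $\|\varpi_j(\phi,E)\|_\infty\lesssim\|\varpi_j\rho\|_\infty$ uniformly in $j$. Since $|X(s)-x|\le C(t_1)\jb v$, \eqref{rep} gives
\[
\|\varpi_j\rho(t)\|_\infty\le C(t_1)\Big(\epsilon+\int_1^t\|\varpi_j\rho(s)\|_\infty ds\Big).
\]
By Gronwall's lemma, $|\sigma|+|\phi|+\D\phi\le C(t_1)\jb x^{-5}$, which decays faster than $\Lambda$.

The density is weakly continuous in time, because it is transported by a measure preserving flow. By \eqref{ell}, compactness and uniqueness for the elliptic problem, $\phi$ is continuous in time with values in $C^{1,\theta}_{\rm loc}(\overline\Omega)$. Hence $\mathcal E$ is continuous on $[1,t_1]$.

If $\mathcal E\le\eps$ on $[1,t_*]$, then $\int_1^{t_*}\|E\|_\infty ds\lesssim\eps$. As $E$ is locally bounded, \eqref{rep} shows that $\|\rho\|_\infty<c_0$ up to a time beyond $t_*$. Together with (1), this proves that \eqref{H} holds for as long as the solution exists.

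\textbf{(3) Existence.} Let $\mathfrak B=\{|\varrho|\le c_0\}$, a closed convex subset of $L^1([1,\infty)\times\Omega,e^{-t-|x|}dt\,dx)$. Given $\varrho\in\mathfrak B$, solve the elliptic problem with density $\varrho$, and transport $\mu+f_0$ by the resulting flow. Let $\rho$ be the density of the perturbation, and let $\mathcal F(\varrho)$ be its truncation to $[-c_0,c_0]$.

The fields of any sequence in $\mathfrak B$ are admissible with uniform constants. By the Arzel\`a--Ascoli theorem, a subsequence converges in the sense of Lemma \ref{flow}(ii), so the flows converge almost everywhere. By Lusin's theorem and the invariance of measure, the transported functions converge locally in measure. They are bounded by $C(t)\jb v^{-15}$, so the densities converge in $L^1_{\rm loc}$. Thus $\mathcal F(\mathfrak B)$ is precompact. If the sequence itself converges, the limit field is the field of its limit, so $\mathcal F$ is continuous.

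Schauder's theorem gives a fixed point. It solves \eqref{pert} as long as $\|\rho\|_\infty\le c_0$, and the argument of (2) shows that this holds for all time.

\textbf{(4) Decay.} By Proposition \ref{init} and Lemma \ref{crude},
\[
|S|\lesssim\epsilon(\Theta_{5\delta,\alpha}+\Theta_{2\delta-1,2}).
\]
Corollary \ref{GS} gives $|\sigma|\lessapprox\epsilon(\Theta_{0,0}+\Theta_{-1,2})$. The same bound follows for $\phi$ and $E$ by \eqref{ell}, and then for $\rho=\sigma-A(\phi)$. This is \eqref{decay} with $t^{C\delta}$, and \eqref{Lp} follows by integration. If $\cO$ is convex, Proposition \ref{convex} gives $|S|\lessapprox\epsilon\Theta_{0,\alpha}$, and the same argument gives the bound without $\Theta_{-1,2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scat}]
We may take $\delta$ small. By \eqref{rep}, \eqref{line} and \eqref{f0},
\[
|f(t,z+tv,v)|\lesssim\epsilon\,\nu(v)\jb z^{-2+2\delta},
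\]
and the right side is in $L^2(\R^6)$. So it suffices to prove convergence in $L^2(\mathcal K)$ for each compact $\mathcal K\subset\{v\ne0\}$.

Choose $t_0$ such that $|z+sv|\ge r$ for $s\ge t_0$ and $(z,v)\in\mathcal K$. By Proposition \ref{char}(i), the characteristic through $(z+tv,v)$ at time $t$ has no reflection on $[t_0,t]$, and it stays within distance $1$ of $z+sv$. Near this line, the field and its log-Lipschitz constant are $O(s^{-5/2})$. Let $\Delta(s)$ be the distance between the positions on two such characteristics, with final times $t<t'$. By \eqref{Y},
\[
\Delta(s)\lesssim t^{-1/2}+\int_s^t\tau^{-3/2}\Delta(\tau)\log\frac{10}{\Delta(\tau)}\,d\tau,\qquad t_0\le s\le t,
\]
with constants depending on $\mathcal K$. By Osgood's lemma, $\Delta\to0$ uniformly as $t\to\infty$, and the same then holds for the velocities.

So the measure preserving injections $\Psi_t(z,v)=\Phi_{t_0,t}(z+tv,v)$ converge uniformly on $\mathcal K$. Approximating $F(t_0)$ in $L^2_{\rm loc}$ by continuous functions, we see that $f(t,z+tv,v)=F(t_0)\circ\Psi_t-\mu$ is Cauchy in $L^2(\mathcal K)$.
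\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{flow}]
Extend $E$ to $\R^3$. Arcs without reflection are unique, by Osgood's criterion. By the Arzel\`a--Ascoli theorem, they depend continuously on the data and on the field, for the convergence in (ii). A transversal reflection is stable under such perturbations. This proves (ii).

It also shows that the data whose characteristic is regular on $[s,t]$, with endpoints in $\Omega$, form an open set. On this set $\Phi_{s,t}$ is injective and preserves measure. This is classical for smooth fields, and follows in general by mollification, since the flows and their inverses converge locally uniformly.

It remains to see that this set has full measure. Fix a bounded set of data and a bounded time interval, and let $d$ be the distance to $\partial\Omega$. Near $\partial\Omega$, the quantity $|V\cdot\nabla d(X)|$ is Lipschitz in time, also across reflections. Stop a characteristic when it first meets $\partial\Omega$ with $|V\cdot n|\le\kappa$. Before that time its reflections are at least $c\kappa$ apart, so it is regular.

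Take a time grid of mesh $\kappa$ that contains the starting time. At the last grid time before it is stopped, a characteristic lies in $\{d\le C\kappa^2,\ |v\cdot\nabla d|\le C\kappa,\ |v|\le C\}$. This set has measure $O(\kappa^3)$, and there are $O(1/\kappa)$ grid times. So the stopped data have measure $O(\kappa^2)$, and we let $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{escape}]
Otherwise there are characteristics $X_k:[-k,k]\to\overline{B_R}$ with $\frac12\le|V_k|\le2$ and $\ddot X_k=E_k+n(X_k)\mathfrak m_k$. Here $|E_k|\le1/k$, and $\mathfrak m_k\ge0$ is carried by the reflection times. Let $\tilde n$ be a smooth compactly supported extension of $n$. Then
\[
\frac d{ds}\big(\tilde n(X_k)\cdot V_k\big)=\mathfrak m_k+O(1).
\]
So the measures $\mathfrak m_k$ are locally bounded, and $V_k$ is locally bounded in $BV$. Along a subsequence, $X_k\to X$ locally uniformly, $V_k\to\dot X$ almost everywhere, and $\mathfrak m_k\rightharpoonup\mathfrak m$. The limit satisfies $\ddot X=n(X)\mathfrak m$, with $\mathfrak m$ carried by $\{X\in\partial\Omega\}$. Since $|V_k|$ is Lipschitz with constant $1/k$, the speed of $X$ is a constant in $[\frac12,2]$. After rescaling time, $X$ is a bounded generalized ray. This contradicts Assumption \ref{A2}.
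\end{proof}

\begin{lemma}\label{conv1}
For $c>-1$ and $0<\gamma<3$,
\[
\int_1^t(1+t-s+|\cdot|)^{-4}*\Theta_{c,\gamma}(s)\,ds\lesssim\log(1+m)\,\Theta_{c,\gamma}(t).
\]
\end{lemma}

\begin{proof}
Let $s\le t/2$. Splitting the convolution at $|y|=(t+|x|)/2$ gives
\[
\int(t+|x-y|)^{-4}\Theta_{c,\gamma}(s,y)\,dy\lesssim s^c(t+|x|)^{-4}.
\]
The integral in $s$ is $\lesssim\Theta_{c,0}(t,x)$.

For $s\ge t/2$ we have $\Theta_{c,\gamma}(s)\approx\Theta_{c,\gamma}(t)$, and the time integral of the kernel at the point $y$ is $\lesssim\jb y^{-3}\jb{y/t}^{-1}$. On $|y|\le\jb x/2$ we have $\Theta_{c,\gamma}(t,x-y)\approx\Theta_{c,\gamma}(t,x)$, which produces the logarithm. On $|y|\ge\jb x/2$ there are two cases. If $|x|\ge t$, the contribution is $\lesssim t|x|^{-4}\|\Theta_{c,\gamma}(t)\|_1$. If $|x|\le t$, it is
\[
\lesssim t^{c+\gamma-3}\int_{|y|\ge\jb x/2}\jb y^{-3}\jb{x-y}^{-\gamma}dy\lesssim t^{c+\gamma-3}\jb x^{-\gamma}.
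\]
Both are $\lesssim\Theta_{c,\gamma}(t,x)$.
\end{proof}

\begin{lemma}\label{conv2}
Let $0<c\le1$, $1\le Z\le t$ and $z=x-tv$. Then
\[
\int\nu(v)\jb z^{-3+c}\jb{z/Z}^{-3}dv\lesssim Z^c(t/m)^\alpha\Pi(t,x).
\]
\end{lemma}

\begin{proof}
The function $P(z)=\jb z^{-3+c}\jb{z/Z}^{-3}$ satisfies $\|P\|_1\lesssim Z^c$ and $P\lesssim Z^c\jb z^{-3}\jb{z/t}^{-2}$. Where $t|v|\ge\jb x/4$, we have $\nu\lesssim(t/m)^\alpha\jb{x/t}^{-10}$, and we use the $L^1$ bound. Elsewhere $\jb z\approx\jb x$, and $\nu$ has integral $\lesssim(m/t)^{3-\alpha}$ over this region. We use the pointwise bound and $m/\jb x\approx\jb{x/t}^{-1}$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I, \emph{Comm. Pure Appl. Math.} 12 (1959).
\bibitem{BD} C. Bardos, P. Degond, Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 2 (1985).
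\bibitem{BMM1} J. Bedrossian, N. Masmoudi, C. Mouhot, Landau damping: paraproducts and Gevrey regularity, \emph{Ann. PDE} 2 (2016).
\bibitem{BMM2} J. Bedrossian, N. Masmoudi, C. Mouhot, Landau damping in finite regularity for unconfined systems with screened interactions, \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{CI} L. Cesbron, M. Iacobelli, Global well-posedness of Vlasov--Poisson-type systems in bounded domains, arXiv:2108.11209.
\bibitem{CT} J.-M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Comm. Math. Phys.} 34 (1973).
\bibitem{CDL} G. Crippa, C. De Lellis, Estimates and regularity results for the DiPerna--Lions flow, \emph{J. Reine Angew. Math.} 616 (2008).
\bibitem{FR} X. Fern\'andez-Real, The Lagrangian structure of the Vlasov--Poisson system in domains with specular reflection, arXiv:1712.01138.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988).
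\bibitem{GNR} E. Grenier, T. T. Nguyen, I. Rodnianski, Landau damping for analytic and Gevrey data, \emph{Math. Res. Lett.} 28 (2021).
\bibitem{Guo} Y. Guo, Singular solutions of the Vlasov--Maxwell system on a half line, \emph{Arch. Rational Mech. Anal.} 131 (1995).
\bibitem{HNR} D. Han-Kwan, T. T. Nguyen, F. Rousset, Asymptotic stability of equilibria for screened Vlasov--Poisson systems via pointwise dispersive estimates, \emph{Ann. PDE} 7 (2021).
\bibitem{HL} L.-B. He, Y. Luo, Large-box transition in nonlinear Landau damping for the Vlasov--Yukawa equation, arXiv:2609.15238.
\bibitem{HNX} L. Huang, Q.-H. Nguyen, Y. Xu, Sharp estimates for screened Vlasov--Poisson system around Penrose-stable equilibria in $\R^d$, $d\ge3$, arXiv preprint (2022).
\bibitem{HNX2} L. Huang, Q.-H. Nguyen, Y. Xu, Nonlinear Landau damping for the 2d Vlasov--Poisson system with massless electrons around Penrose-stable equilibrium, arXiv preprint (2022).
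\bibitem{HPS} W. Huang, B. Pausader, M. Suzuki, The Vlasov--Poisson system with a perfectly conducting wall: convex domains, arXiv preprint (2024).
\bibitem{HV} H. J. Hwang, J. J. L. Vel\'azquez, Global existence for the Vlasov--Poisson system in bounded domains, arXiv:0810.3452.
\bibitem{IN} A. D. Ionescu, Q.-H. Nguyen, Nonlinear Landau damping for the unconfined Vlasov--Poisson system in 2D, arXiv:2609.28251.
\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, Nonlinear Landau damping for the Vlasov--Poisson system in $\R^3$: the Poisson equilibrium, \emph{Ann. PDE} 10 (2024).
\bibitem{Kim} C. Kim, Nonlinear asymptotic stability of inhomogeneous steady solutions to boundary problems of Vlasov--Poisson equation, arXiv:2210.00677.
\bibitem{La} L. Landau, On the vibrations of the electronic plasma, \emph{J. Phys. USSR} 10 (1946).
\bibitem{MPPP} C. Marchioro, A. Pellegrinotti, E. Presutti, M. Pulvirenti, On the dynamics of particles in a bounded region: a measure theoretical approach, \emph{J. Math. Phys.} 17 (1976).
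\bibitem{MS} R. Melrose, J. Sj\"ostrand, Singularities of boundary value problems I, \emph{Comm. Pure Appl. Math.} 31 (1978).
\bibitem{Mo} C. S. Morawetz, The decay of solutions of the exterior initial-boundary value problem for the wave equation, \emph{Comm. Pure Appl. Math.} 14 (1961).
\bibitem{MV} C. Mouhot, C. Villani, On Landau damping, \emph{Acta Math.} 207 (2011).
\bibitem{Pe} O. Penrose, Electrostatic instabilities of a uniform non-Maxwellian plasma, \emph{Phys. Fluids} 3 (1960).
\bibitem{WXX} Y. Wang, M. Xiao, H. Xiong, Nonlinear Landau damping for the two-species screened Vlasov--Poisson system with large initial distributions, arXiv:2603.16767.
\bibitem{Max} Nonlinear Landau damping near a Maxwellian for the Vlasov--Poisson system in $\R^3$, preprint, arXiv:2612.46605.
\end{thebibliography}
\end{document}
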